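\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\renewcommand{\O}{{\mathcal O}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wt}{\widetilde}

\title{The Clemens-Griffiths obstruction for all smooth quartic threefolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\sloppy

We find points of multiplicity five on the theta divisor of the
intermediate Jacobian of an arbitrary smooth quartic threefold, and we
compute their tangent cones. It follows that this intermediate Jacobian
is never a product of Jacobians of curves.

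\section{Statement of the results.}

\subsection{} The base field is $\CC$. Let $S_d$ be the space of forms
of degree $d$ on $\CC^5$. For $x\in\CC^5$ we write $x^d\in S_d^*$ for
evaluation at $x$. Let $X\subset\PP^4$ be a smooth quartic with equation
$F$ and hyperplane class $H$. Its intermediate Jacobian $J=J(X)$ is a
principally polarized abelian variety of dimension $30$, with
$H_1(J,\Z)=H_3(X,\Z)$. Any effective divisor in the class of the
polarization will be called a theta divisor.

The residue map $P\mapsto\operatorname{Res}(P\Omega/F^2)$ identifies
$H^{2,1}(X)$ with the quotient of $S_3$ by the span of the partial
derivatives of $F$ (see \cite{G}). So the tangent space of $J$ is
$$V=V_F=\{\phi\in S_3^*:\ \phi(\partial_vF)=0\text{ for all }v\in\CC^5\}.$$

\subsection{} For $l\in S_1$ and $\phi\in S_3^*$ consider the symmetric
bilinear form $\phi_l(a,b)=\phi(lab)$ on $S_1$. Put
$\Delta_l(\phi)=\det\phi_l$; this is a quintic form on $S_3^*$.

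We call a non-zero $l\in S_1$ \emph{determinantal} for $X$ if
$$F=\det M+lG,$$
where $M$ is a $4\times4$ matrix of linear forms and $G\in S_3$. We will
see in \ref{sections} that every $X$ has many such $l$.

\subsection{Theorem.}\label{cone} Let $X$ be a smooth quartic threefold
and let $l$ be determinantal for $X$. Then $J(X)$ has a theta divisor
with local equation at the origin
$$\Delta_l|_V+(\text{terms of order}\ge6).$$

\subsection{Theorem.}\label{main} For every smooth quartic threefold
$X\subset\PP^4$ the principally polarized abelian variety $J(X)$ is
indecomposable and is not the Jacobian of a curve.

\medskip\noindent
\emph{Remark.} That $J(X)$ is not a product of Jacobians was known for
general $X$. The statement for all smooth $X$ is listed as open in
\cite{Zh}; see \ref{history}.

\section{Proof of the theorems.}

\subsection{}\label{pre} We need three standard facts. Homology has
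integer coefficients.

(a) \emph{Characteristics.} Let $A$ be a principally polarized abelian
variety. By a quadratic form we mean a map $q:H_1(A)\to\Z/2\Z$ with
$q(x+y)=q(x)+q(y)+x\cdot y$. Choose a symplectic basis $a_i,b_i$, with
period matrix $\tau$, and put $\epsilon_i=q(a_i)$, $\epsilon'_i=q(b_i)$.
The function
$$\theta_q(z)=\sum_{n\in\Z^g+\epsilon/2}
\exp\bigl(\pi i\,{}^tn\tau n+2\pi i\,{}^tn(z+\epsilon'/2)\bigr)$$
defines a symmetric theta divisor $\Theta_q$ which depends only on $q$,
and all symmetric theta divisors arise in this way. Let $\nu\in A$ and
let $\beta$ be a lift of $\nu$ to the tangent space. The theta divisors
satisfying $-\Theta=\Theta+\nu$ are exactly the divisors
$\Theta=\Theta_q-\beta/2$. We then write $q=q(\Theta,\beta)$. For
$x\in H_1(A)$ one has
\begin{equation}\label{shift}
q(\Theta,\beta+x)(y)=q(\Theta,\beta)(y)+x\cdot y.
\end{equation}

(b) \emph{Tangent cones for Jacobians.} Let $C$ be a curve of genus
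$g\ge2$. By the Riemann-Kempf theorem (\cite{K}; \cite{ACGH}, ch.~VI) the
tangent cone of $W_{g-1}$ at $L$ has equation $f=\det(s_it_j)$, where
$s_i$ and $t_j$ are bases of $H^0(L)$ and $H^0(\omega_CL^{-1})$. If a
tangent vector $\phi$ lies over a point of the canonical curve, then the
matrix $(s_it_j)$ has rank $\le1$ at $\phi$. Hence
$\partial_\phi^2f=0$. These vectors $\phi$ span the tangent space.

(c) \emph{Degenerations} (see \cite{Z1}, \cite{GGK}). Let $\XX$ be a
smooth fourfold, projective over a disc with coordinate $t$, whose fibers
$X_t$, $t\ne0$, are smooth quartics. Assume that $X_0$ either has a
single node or is a reduced union of two smooth components meeting
transversally. Let $\Lambda\subset H_3(X_t)$ be the lattice of monodromy
invariants and $W$ its radical. Choose a symplectic basis such that
$a_1,\dots,a_r$ span $W$. Then
$$\tau(t)=\frac{\log t}{2\pi i}\begin{pmatrix}N&0\\0&0\end{pmatrix}
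+(\text{a matrix holomorphic at }0),$$
where $N$ is positive definite of size $r$. The normalized forms are a
frame of the canonical extension of the bundle $H^{2,1}$. For a node,
$N=(1)$ and $a_1$ is the vanishing cycle.

Let $\zeta$ be a codimension $2$ cycle homologous to zero on $\XX$. Then
the Abel-Jacobi invariant of $\zeta|_{X_t}$ has a lift $\beta(t)$ which
is holomorphic at $0$, and this lift is unique up to $\Lambda$. In the
reducible case the last $30-r$ coordinates of $\beta(0)$ represent the
Abel-Jacobi invariant of the restriction of $\zeta$ to the components.

\subsection{}\label{family} Let $B$ be the variety of triples
$b=(l,M,G)$ such that $l\ne0$ and $F=\det M+lG$ defines a smooth quartic
$X$. It is open in a vector space. Let $\Pi$ be the hyperplane $l=0$,
and put $Y=X\cap\Pi$. The cokernel $\FF$ of
$M:\O_\Pi(-1)^4\to\O_\Pi^4$ is a sheaf on $X$, and these sheaves form a
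flat family over $B$.

Let $\Gamma\subset\Pi$ be defined by the maximal minors of the first
three rows of $M$. Whenever $\Gamma$ is a curve, it has degree $6$ and
arithmetic genus $3$, and $c_2(\FF)=H^2-\Gamma$. In this case, varying the
last row and $G$ gives all quartics containing $\Gamma$. If $Y$ is smooth
then $\FF=\O_Y(\Gamma)$. Denote by $\nu(b)\in J(X)$ the Abel-Jacobi
invariant of
$$-2c_2(\FF)-H^2=2\Gamma-3H^2.$$

\subsection{Proposition.}\label{exist} There is a holomorphic family of
theta divisors $\Theta_b\subset J(X)$, $b\in B$, with
$-\Theta_b=\Theta_b+\nu(b)$. It is equivariant under linear changes of
coordinates, under even permutations of the rows of $M$, and under
simultaneous rescaling of one row and of $G$.

\medskip
The proof is given in \ref{existp}. Let $m$ be the minimum over $B$ of
the multiplicity of $\Theta_b$ at the origin. Let $f_b$ be the term of
degree $m$ in a local equation of $\Theta_b$. The forms $f_b$ make up a
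non-zero section $f$ of a line bundle on
$$\VV=\{(b,\phi):\ b\in B,\ \phi\in V_F\}.$$

Let $\VV^\circ\subset\VV$ be the open subset where $\phi_l\ne0$. The
$\phi$ with $\phi_l=0$ form a space of dimension $20$, so the complement
of $\VV^\circ$ has codimension $\ge10$ in each $V_F$. For $v\ne0$ the
space $\partial_v(lS_3)$ contains $lS_2$. Therefore,
\begin{equation}\label{onto}
\text{if }\phi_l\ne0,\text{ then }\
G\mapsto\bigl(\phi(\partial_i(lG))\bigr)_i\ \text{ maps }S_3
\text{ onto }\CC^5.
\end{equation}
Hence the map $p:(b,\phi)\mapsto(l,\phi)$ is smooth on $\VV^\circ$, with
irreducible fibers. Let $p_i$ be the map on $\VV^\circ$ which forgets
only $G$ and the $i$-th row of $M$. By (\ref{onto}) it is the restriction
of a vector bundle projection to an open subset, and the kernels of
$dp_1,\dots,dp_4$ span the kernel of $dp$.

\subsection{Proposition.}\label{lower} One has $m\ge5$. If $m=5$ then $f$
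has no zeros on a general line in a general fiber of $p_4$.

\subsection{Proposition.}\label{upper} One has $m\le5$. If $m=5$ then
some $f_b$ is not the fifth power of a linear form.

\subsection{Proposition.}\label{sections} For every smooth quartic $X$
there is an irreducible hypersurface $\HH\subset\PP(S_1)$ whose general
point is determinantal and cuts out a surface which is smooth or has a
single node.

\medskip
These three propositions are proved in \ref{lowerp}, \ref{upperp} and
\ref{sectionsp}. First we deduce the theorems from them.

\subsection{}\emph{Proof of Theorem \ref{cone}.} By \ref{lower} and
\ref{upper} we have $m=5$. Let $Z$ be the divisor of $f$ on $\VV^\circ$.
If $f$ had an isolated zero on a line in a fiber of $p_4$, it would have
zeros on all nearby lines, contrary to \ref{lower}. So $Z$ is a union of
fibers of $p_4$. By symmetry the same holds for every $p_i$. Thus $Z$ is
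tangent to the fibers of $p$, and hence is a pull-back under $p$.

Fix $l$. By equivariance $Z$ restricts to a divisor over this $l$. This
divisor comes from a divisor on the open cone of those $\phi\in S_3^*$
for which $(l,\phi)$ lies in the image of $p$. The complement of the cone
meets a subspace $V_F$ in codimension $\ge10$, so it contains no
hypersurface. By the theorems of Remmert-Stein and Chow our divisor is
defined by a homogeneous polynomial $D_l$ on $S_3^*$. The ratio $f/D_l$
is invertible outside codimension $2$, and hence everywhere. Therefore
$D_l$ has degree $5$, and for \emph{every} $b=(l,M,G)\in B$ the form
$f_b$ is a non-zero constant times $D_l|_{V_F}$.

Regard $D_l\in\Sym^5S_3$ as a symmetric polynomial in vectors
$x_1,\dots,x_5\in\CC^5$ which is cubic in each of them. It is a
semi-invariant of the stabilizer of $l$ in $GL_5$, and the characters of
this group are the powers of the determinant. By the first fundamental
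theorem for $SL_5$, it is proportional to
$$\det(x_1,\dots,x_5)^k\prod_i l(x_i)^{3-k}$$
for some $0\le k\le 3$. Symmetry forces $k=0$ or $k=2$. The first case
gives $D_l(\phi)=\phi(l^3)^5$, which is excluded by \ref{upper}. The
second gives $\Delta_l$.

\subsection{Lemma.}\label{det} Let $K$ be a subspace of codimension
$\le1$ in the space of symmetric $5\times5$ matrices, and let $u\in K$.

(i) The polynomial $\det|_K$ is irreducible.

(ii) If $\partial_u^2\det$ vanishes on $K$ then $\rk u\le1$.

(iii) If $\partial_u\det$ vanishes on $K$ then $u=0$.

\emph{Proof of the lemma.} We may assume that $K$ is a hyperplane.

(i) The singular locus of $\{\det=0\}\subset\PP^{14}$ is irreducible of
dimension $11$ and spans $\PP^{14}$. The smooth points at which a given
hyperplane is tangent have a common kernel, so they lie in a $\PP^9$.
Hence the hypersurface $\det|_K=0$, which has dimension $12$, is singular
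in dimension $\le10$. So it is reduced and irreducible.

(ii) Suppose that $\rk u\ge2$. Diagonalizing $u$, we see that
$\partial_u^2\det$ is a non-zero combination of $3\times3$ minors. If it
had a linear factor, the irreducible variety of matrices of rank $\le2$
would lie on a quadric. This is the secant variety of the Veronese
variety. So the quadric would be singular along the Veronese variety,
which spans $\PP^{14}$. This is absurd.

(iii) If $u\ne0$ then $\rk u=1$ by (ii). So $\partial_u\det$ is a generic
symmetric $4\times4$ determinant, which has no linear factor.

\subsection{Lemma.}\label{finite} Let $X$ be a smooth quartic and
$\HH\subset\PP(S_1)$ an irreducible hypersurface.

(i) If $\phi\in V$ and $\phi_l=0$ for all $l\in\HH$, then $\phi=0$.

(ii) There is a finite set $\Xi\subset\PP^4$ with the following property.
If $\phi\in V$ and $\rk\phi_l\le1$ for all $l\in\HH$, then there is
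$x\in\Xi$ such that $\phi_l\in\CC x^2$ for all $l\in\HH$.

\emph{Proof of the lemma.} Choose $y\ne0$ such that the span of $\HH$
contains $y^\perp=\{l:l(y)=0\}$. If $\phi_l=0$ for all $l\in y^\perp$
then $\phi\in\CC y^3$. But $y^3\notin V$, since $dF(y)\ne0$. This proves
(i).

Let $\phi\ne0$ be as in (ii). Consider the homogeneous map
$l\mapsto\phi_l(l,\cdot)\in\CC^5$ on the cone over $\HH$. Its
differential has rank $\le1$, so its image lies in a line $\CC x$. If the
map is non-zero, then $\phi_l\in\CC x^2$ for all $l\in\HH$. If it is
zero, the cubic $l\mapsto\phi(l^3)$ is singular along $\HH$. Then
$\HH=\PP(y^\perp)$, the cubic is divisible by $l(y)^2$, and the same
conclusion holds with $x=y$.

Suppose that $x$ and $y$ are not proportional. Write $\phi_l=a(l)x^2$ for
$l\in y^\perp$. The symmetry of $\phi$ gives $a(l)l'(x)=a(l')l(x)$, so
$a(l)=c\,l(x)$ for a constant $c$. Hence $\phi=cx^3+c'y^3$, and $c\ne0$
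as above. The condition $\phi\in V$ reads $c\,dF(x)+c'dF(y)=0$. Since $X$
is smooth, $dF:\PP^4\to\PP(S_1)$ is a finite morphism. We take for $\Xi$
its fiber through $y$.

\subsection{}\emph{Proof of Theorem \ref{main}.} Take $\HH$ from
\ref{sections}, and let $l\in\HH$ be general. Let $K$ be the image of $V$
under $\phi\mapsto\phi_l$. Its annihilator consists of the $a\in S_2$
such that $la=\partial_vF$ for some $v$. If the annihilator had dimension
$\ge2$, we could find such a $v\ne0$ with $l(v)=0$. The hyperplane
section would then be a cone, which it is not. So Lemma \ref{det} applies
to $K$. By Theorem \ref{cone} the irreducible quintic $\Delta_l|_V$ is a
tangent cone of the theta divisor.

Let $J=\prod J_i$ be a decomposition into principally polarized factors,
with tangent spaces $V_i$. A tangent cone of the theta divisor is a
product of forms on the $V_i$. So $\Delta_l|_V$ depends on a single
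$V_i$. By \ref{det}(iii) we get $\phi_l=0$ for all $\phi\in V_j$,
$j\ne i$. Since $\HH$ is irreducible, one index $i$ serves for all
$l\in\HH$. By \ref{finite}(i), $V_j=0$ for $j\ne i$. Thus $J$ is
indecomposable.

Suppose that $J$ is the Jacobian of a curve, and let $\phi\in V$ lie over
a point of the canonical curve. By \ref{pre}(b) and \ref{det}(ii) we have
$\rk\phi_l\le1$ for general $l\in\HH$, and hence for all $l\in\HH$. By
\ref{finite}(ii) the canonical curve is covered by finitely many linear
subspaces of the form $\{\phi:\phi_l\in\CC x^2\}$. It is irreducible and
spans $V$, so $\dim K\le1$. This contradicts $\dim K\ge14$.

\subsection{}\label{existp}\emph{Proof of Proposition \ref{exist}.} The
solutions of $-\Theta=\Theta+\nu(b)$ form a finite unramified covering of
$B$. A section over a dense Zariski open subset extends uniquely to $B$.
So we may assume that $Y$ is smooth.

Consider any smooth quartic $X$ with a smooth hyperplane section $Y$.
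Then $X\setminus Y$ is a Milnor fiber of the cone over $Y$. So
$H_3(X\setminus Y)$ is spanned by vanishing cycles and carries a unique
quadratic form $q_0$ equal to $1$ on all of them (see \cite{B3}). By
uniqueness, $q_0$ is invariant under the monodromy of the family of all
pairs $(X,Y)$. We have the exact sequence
$$H_2(Y)\stackrel{\text{tube}}{\longrightarrow}H_3(X\setminus Y)
\longrightarrow H_3(X)\longrightarrow0.$$
Tubes lie in the radical of the intersection form, so
$q_0\circ\text{tube}$ is a linear form on $H_2(Y)$. It is monodromy
invariant. By the Picard-Lefschetz formula it kills the vanishing cycles
of $Y$, and these span the classes of degree $0$. So it is either zero or
the degree modulo $2$. If it were zero, $q_0$ would descend to an
invariant quadratic form on $H_3(X)$. This is impossible, because the
monodromy group of quartic threefolds is the full integral symplectic
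group (\cite{B3}, Th.~4). Thus
$$q_0(\text{tube}(\gamma))=\deg\gamma\bmod2.$$

Now let $b\in B$, and let $\beta$ be a $3$-chain in $X$ whose boundary is
the divisor $2\Gamma-3H|_Y$ of $Y$. Integration over $\beta$ gives a lift
of $\nu(b)$, which we also call $\beta$. Intersection with $\beta$ is a
linear form on $H_3(X\setminus Y)$. Its value on $\text{tube}(\gamma)$ is
$\pm\gamma\cdot(2\Gamma-3H)\equiv\deg\gamma\bmod2$. Therefore
$y\mapsto q_0(y)+\beta\cdot y$ descends to a quadratic form $q_\beta$ on
$H_3(X)$. Put
$$\Theta_b=\Theta_{q_\beta}-\beta/2.$$
By (\ref{shift}) this does not depend on $\beta$. By continuity it does
not depend on the choice of the divisors in their linear systems. So
$\Theta_b$ is determined by $(X,Y,\FF)$, which gives the equivariance.

\subsection{}\label{lowerp}\emph{Proof of Proposition \ref{lower}.} Fix a
general $l$ and general first three rows, so that $\Gamma$ is a smooth
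curve. A line in a fiber of $p_4$ gives two quartics $F,F'$ containing
$\Gamma$ and a vector $\phi\in V_F\cap V_{F'}$ with $\phi_l\ne0$. By
(\ref{onto}) such triples form an irreducible variety. Every pair
$(F,F')$ occurs, since $\dim(V_F\cap V_{F'})\ge25>20$. So a general line
gives a general pencil of quartics through $\Gamma$, and $f$ does not
vanish identically on it.

The ideal of $\Gamma$ is generated in degrees $\le3$. So the quartics
through $\Gamma$ form a very ample system on the blow-up of $\PP^4$ along
$\Gamma$. They also generate the rank $3$ bundle $N^*_{\Gamma/\PP^4}(4)$,
so those singular at a point of $\Gamma$ have codimension $2$. Thus the
total space $\XX\subset\PP^4\times\PP^1$ of our pencil is smooth, and each
singular fiber has a single node, which lies off $\Gamma$. The number of
singular fibers is the degree of the discriminant, $5\cdot3^4=405$. We
need two more numbers.

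Let $\EE$ be the canonical extension of $H^{2,1}$ to $\PP^1$. By Zucker's
description of the Hodge structure on $H^4(\XX)$ (see \cite{Z2}) one has
$H^0(\EE(-2))=H^{3,1}(\XX)$. This space has dimension $35$, because $\XX$
is the blow-up of $\PP^4$ along a complete intersection of type $(4,4)$.
The periods of the residues grow at most logarithmically at a node. So the
residues define a generically surjective map $S_3\otimes\O\to\EE(-2)$.
Hence $H^1(\EE(-2))=0$ and $\deg\EE(-2)=5$, that is,
$$\deg\EE=65.$$
The map kills the subbundle $\O(-1)^5$ of partial derivatives. Comparing
degrees, we see that $\EE(-2)$ is the quotient by this subbundle.
Therefore $\phi$ defines a morphism $\EE\to\O(2)$ on the whole of
$\PP^1$.

Next, put $\zeta=2[\Gamma\times\PP^1]-3H^2$ on $\XX$. The normal bundle
of $\Gamma\times\PP^1$ in $\XX$ is the kernel of a surjection
$N_{\Gamma/\PP^4}\to\O(4,1)$, and $\deg N_{\Gamma/\PP^4}=34$. So
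$[\Gamma\times\PP^1]^2=48-34=14$. Since $H^2\cdot[\Gamma\times\PP^1]=0$
and $H^4=1$, we get
$$\zeta^2=4\cdot14+9=65.$$

We now count the zeros of $f$ on the pencil. Locally on the base choose a
symplectic basis and a lift $\beta$ of $\nu$, and put
$q=q(\Theta,\beta)$. Let $h$ be the value at $\phi$ of the term of degree
$m$ of $\theta_q(z+\beta/2)$. Put $T=\im\tau$, $y=\im(\beta/2)$ and
$$\rho=|h|^2(\det T)^{1/2}\exp(-2\pi\,{}^ty\,T^{-1}y).$$
The last two factors give the usual invariant norm of a theta function,
and the terms of degree $<m$ vanish. So $\rho$ is independent of the
basis and of $\beta$. It depends only on a trivialization of $\O(2)$, and
it transforms like the squared modulus of a section of $\O(2m)$. Writing
$dd^c=\frac{i}{2\pi}\partial\bar\partial$, we see that $dd^c\log\rho$ is a
current on $\PP^1$ of total mass $2m$.

Let $t$ be a coordinate at a singular fiber. The vanishing cycle $a_1$ is
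primitive, since the vanishing cycles are conjugate and span $H_3$. So
$\zeta$ is homologous to zero near this fiber, and by \ref{pre}(c) we may
take $\beta$ holomorphic at $t=0$. Then $q$ is invariant under the
transvection in $a_1$, which forces $q(a_1)=1$. Thus $n_1$ runs over
$\Z+\frac12$ in the series for $\theta_q$. Hence $h=t^{1/8}h_0$ with
$h_0$ holomorphic. Moreover, $\det T$ grows like $\log(1/|t|)$ and
${}^ty\,T^{-1}y$ is bounded, so these factors give no mass at $t=0$.

The integral of $-dd^c\log\det T$ is $\deg\EE$. In real coordinates
$\beta=u+\tau v$ one has
$$dd^c(2\pi\,{}^ty\,T^{-1}y)=\tfrac14\sum du_i\wedge dv_i
=\tfrac18\langle d\beta,d\beta\rangle\ge0.$$
Here $d\beta$ is a closed $L^2$ form with values in $H_3(X_t,\mathbb R)$.
It represents the class of $\zeta$ in the middle term of the Leray
filtration of $H^4(\XX)$ (see \cite{Z2}). So the integral of
$\langle d\beta,d\beta\rangle$ is $|\zeta^2|=65$.

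Let $n\ge0$ be the number of zeros of $h$ at the smooth fibers plus the
number of zeros of the functions $h_0$ at the singular ones. The
Poincar\'e-Lelong formula gives
$$2m=n+\frac{405}{8}-\frac{65}{2}-\frac{65}{8}=n+10.$$
Both assertions follow.

\subsection{}\label{upperp}\emph{Proof of Proposition \ref{upper}.} We let
$X$ degenerate to a union of two quadrics and identify the limit of
$\Theta_b$.

(i) \emph{The family.} Fix $l$ and general quadrics $Q,Q'$ in $\PP^4$.
Then $\Sigma=Q\cap Q'$ is a del Pezzo surface of degree $4$, and
$E=\Sigma\cap\Pi$ is an elliptic curve. Take a general line
$\ell\subset Q\cap\Pi$. Take a general curve $R$ of type $(2,3)$ on the
quadric surface $Q'\cap\Pi$ through the two points of $\ell\cap E$. Put
$\Gamma=\ell\cup R$. On $\Pi$ there is an exact sequence
$$0\to I_\ell(-2)\to I_\Gamma\to\O_{Q'\cap\Pi}(-2,-3)\to0.$$
It shows that $\Gamma$ is arithmetically Cohen-Macaulay, with ideal
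generated by four cubics. By the Hilbert-Burch theorem these are the
maximal minors of a $3\times4$ matrix of linear forms. We use this matrix
as the first three rows of $M$.

Let $F_1$ be a general quartic in $\PP^4$ containing $\Gamma$. By the
same sequence, $F_1$ cuts on $E$ the ten points of $R\cap E$ and six other
distinct points. Let $P_1=R\cap E-\ell\cap E$, and let $P_2$ consist of
the remaining eight of these sixteen points. The class of $P_1-2H$ on $E$
is the difference of the two pencils of degree $2$ cut by a ruling of
$Q'\cap\Pi$ and a ruling of $Q\cap\Pi$. Such a pencil determines its
quadric, so $P_1\not\sim2H$.

For $\lambda\in\CC$ let $C_\lambda\subset\Sigma$ be the curve
$F_1=\lambda l^4$. It meets $E$ transversally in $P_1+P_2$. When
$C=C_\lambda$ is smooth, it has genus $25$ and $\omega_C=\O_C(3)$. The
quartics
$$X_t:\quad QQ'+t(F_1-\lambda l^4)=0$$
are then smooth for small $t\ne0$, locally uniformly in $\lambda$. They
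contain $\Gamma$, so they come from a family of points of $B$.

Blow up the component $Q$ of the central fiber in the total space. We get
a family $\XX$ as in \ref{pre}(c), with central fiber
$\wt Q\cup_\Sigma Q'$, where $\pi:\wt Q\to Q$ is the blow-up along $C$.
Thus $J(\wt Q)=J(C)$ and $J(Q')=0$. For $x\in C$ put $e_x=\pi^{-1}(x)$.

(ii) \emph{The limit of $\nu$.} Near $C$ the original family is
$uv+tw=0$, and we blow up the ideal $(u,t)$. From this one reads off the
restrictions of the proper transform $\mathcal G$ of the constant family
of curves $\Gamma$. On $Q'$ it is $R$. On $\wt Q$ it is the proper
transform of $\ell$ plus $\sum_{x\in R\cap E}e_x$, which is rationally
equivalent to $\pi^*\ell+\sum_{x\in P_1}e_x$. Consider the cycle
$$\zeta=2\mathcal G-3H^2+H\cdot[Q'].$$
Its restriction to $Q'$ has degree $10-6-4=0$. Its restriction to $\wt Q$
is equivalent to $\sum_{P_1}e_x-\sum_{P_2}e_x$. Since $H^3(\Sigma)=0$, the
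cycle $\zeta$ is homologous to zero on $\XX$. So $\nu$ has a lift
$\beta(t)$ holomorphic at $0$, and $\beta(0)$ projects to a lift
$\bar\beta$ of
$$\nu_C=\O_C(P_1-P_2)\in J(C).$$

Put $L=\O_C(H+P_1)$. It has degree $24$, and $L^2\omega_C^{-1}=\nu_C$.
Hence $\Theta_C=W_{24}-L$ satisfies $-\Theta_C=\Theta_C+\nu_C$. Since
$P_1\not\sim2H$ on $E$, the points of $P_1$ impose independent conditions
on quadrics. So the multiplicity of $\Theta_C$ at the origin is
\begin{equation}\label{five}
h^0(L)=h^0(\O_C(2H-P_1))=13-8=5.
\end{equation}

(iii) \emph{The lattice $\Lambda$.} The fiber $X_t$ is glued from the
complements of tubular neighborhoods of $\Sigma$ in $\wt Q$ and in $Q'$.
There is an exact sequence
$$0\to H_2(\Sigma)/\Z H\stackrel{\text{tube}}{\longrightarrow}
H_3(\wt Q\setminus\Sigma)\to H_1(C)\to0,$$
so the middle group is free of rank $55$. The cokernel of its map to
$H_3(X_t)=\Z^{60}$ embeds in $H_3(Q',\Sigma)=\Z^5$. Hence this map is
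injective, with primitive image. The image is monodromy invariant. By the
Clemens-Schmid sequence the logarithm of the monodromy has rank
$b_2(\Sigma)-1=5$. So $\Lambda=H_3(\wt Q\setminus\Sigma)$ and
$\Lambda/W=H_1(C)$.

Given a $2$-chain in $\Sigma$ with boundary on $C$, take the tube over it
in $\wt Q$ and close it up by discs in the curves $e_x$. This defines a
map $H_2(\Sigma,C)\to\Lambda$. It is surjective by the exact sequence
above, because $H_1(\Sigma)=0$.

We claim that a linear form $\psi:\Lambda\to\Z/2\Z$ invariant under the
monodromy in $\lambda$ is zero. We may add any $lG$ to $F_1$, so the
function $F_1/l^4$ on $\Sigma\setminus E$ has non-degenerate critical
points with distinct critical values. It is topologically trivial at
infinity, since all $C_\lambda$ are transversal to $E$. So its thimbles
span $H_2(\Sigma\setminus E,C\setminus E)$. This group maps onto
$H_2(\Sigma,C)$, because $H_0(E,E\cap C)=0$.

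Each singular $C_\lambda$ has a single node, and it is irreducible.
Indeed, by the Hodge index theorem a component of degree $0<d<16$ would
have intersection number $\ge4d-d^2/4>1$ with the rest. So for every
thimble $\delta$ there is $x\in H_2(\Sigma,C)$ with
$\partial x\cdot\partial\delta=1$. The corresponding monodromy sends $x$
to $x\pm\delta$. Hence $\psi$ kills the image of $\delta$, and the claim
follows.

(iv) \emph{The limit of $\Theta_b$.} Put $q=q(\Theta_b,\beta)$ and
$\bar q=q(\Theta_C,\bar\beta)$. The difference between $q|_\Lambda$ and
the pull-back of $\bar q$ is a linear form on $\Lambda$. By (\ref{shift})
it does not depend on $\beta$. So it is invariant under the monodromy in
$\lambda$, and it vanishes by (iii). In particular $q|_W=0$.

Thus $\epsilon_1=\dots=\epsilon_5=0$ in the basis of \ref{pre}(c). As
$t\to0$, only the terms of $\theta_q$ with $n_1=\dots=n_5=0$ survive. So
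$\theta_q(z+\beta(t)/2)$ converges, locally uniformly in $z$, to
$\theta_{\bar q}(\bar z+\bar\beta/2)$, where $\bar z$ denotes the last
$25$ coordinates. The limit is an equation of $\Theta_C$. By (\ref{five})
it vanishes to order exactly $5$ at the origin, whence $m\le5$.

If $m=5$, the quintic terms converge to the tangent cone of $\Theta_C$.
By \ref{pre}(b) this cone is not the fifth power of a linear form. The
same is then true of $f_b$ for small $t$.

\subsection{}\label{sectionsp}\emph{Proof of Proposition \ref{sections}.}
The determinants of $4\times4$ linear matrices are dense in a hypersurface
in the space of quaternary quartics (see \cite{B4}, \S6). This
hypersurface is defined by an $SL_4$-invariant of some degree $k>0$.
Evaluating it on the hyperplane sections of $X$ gives a section of $\O(k)$
on $\PP(S_1)$. Let $\HH$ be an irreducible hypersurface on which this
section vanishes, and let $Y\subset\Pi$ be cut out by a general point of
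$\HH$. Either $Y$ is smooth, or $\HH$ is the dual variety of $X$ and $Y$
has a single node.

Let $\wt Y$ be the minimal resolution of $Y$. The surface $Y$ is a limit
of smooth determinantal quartics. After a base change and a simultaneous
resolution, their bundles $\O(\Gamma)$ specialize to a class $D$ on
$\wt Y$ with $D\cdot H=6$ and $D^2=4$. Both $D-H$ and $2H-D$ have degree
$2$ and square $-4$. We claim that no such class $A$ is effective.

The lines on $X$ form a family of dimension $\le1$, and the smooth conics
a family of dimension $\le2$. Indeed, the general member of a covering
family is free, which excludes lines and bounds the dimension for conics.
A larger family sweeping out a surface would give a plane or a quadric in
$X$.

If $Y$ is smooth, an effective $A$ is the sum of two skew lines. These
span $\Pi$, which is impossible since $\dim\HH=3$.

Let $Y$ be nodal. A general hyperplane through a line of $X$ cuts out a
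smooth surface. So the tangent hyperplanes which contain lines of $X$
form a family of dimension $\le2$, and $Y$ contains no line. Thus an
effective $A$ has the form $c+ae$, where $c$ is a smooth conic, $e$ is the
exceptional curve, and $c\cdot e\in\{0,1\}$. The equation $A^2=-4$ gives
$a^2-a(c\cdot e)=1$. Hence $c\cdot e=0$, so $c$ misses the node. On the
other hand, by the dimension count for conics, all hyperplanes containing
the plane of $c$ are tangent to $X$. By Bertini's theorem and continuity,
each of them is tangent at a point of this plane. So the plane section of
$X$ has infinitely many singular points, and it equals $2c$. Then the node
of $Y$ lies on $c$. This contradiction proves the claim.

By Riemann-Roch and Serre duality, $D-H$ and $D-2H$ now have no
cohomology. Neither has the restriction of $D-H$ to a smooth curve in
$|H|$. The restriction sequences then show that $D$ has only $H^0$ and
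that $D-3H$ has only $H^2$. Both spaces have dimension $4$. Beilinson's
spectral sequence \cite{Be} therefore represents the derived direct image
of $\O(D)$ on $\Pi$ by a complex $\O_\Pi(-1)^4\to\O_\Pi^4$. This complex is
exact precisely off $Y$. So its determinant is an equation of $Y$, as
required.

\section{Concluding remarks.}

\subsection{}\label{history} Clemens and Griffiths \cite{CG} proved that
the intermediate Jacobian of a rational threefold is a product of
Jacobians. So Theorem \ref{main} gives another proof that every smooth
quartic is irrational, a theorem which Iskovskikh and Manin \cite{IM}
obtained by different means. For a general quartic the obstruction was
established by degeneration (Tyurin \cite{T}, Bardelli \cite{Ba}) and by
means of the automorphisms of the Klein quartic threefold (Farb
\cite{F}). These methods do not reach all members of the family. The
obstruction was known for all smooth cubics \cite{CG}, intersections of
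three quadrics \cite{B1} and quartic double solids \cite{V}. The closest
precedent for Theorem \ref{cone} is the description, due to Mumford and
Beauville \cite{B2}, of the triple point of the theta divisor of a cubic
threefold.

The count in \ref{lowerp} is modelled on the theory of curves. There the
vanishing of theta functions along the boundary is used to compute divisor
classes (see \cite{Co}), and, going back to Klein, to identify modular
forms with covariants (see \cite{CFG}).

\subsection{} Zhang \cite{Zh} asks whether every smooth Fano threefold
whose intermediate Jacobian is a product of Jacobians is rational, and
verifies this for the general member of each family. Theorem \ref{main}
settles one of the five cases which he lists as open. We do not treat the
other four: sextic double solids, intersections of a quadric and a cubic,
Gushel-Mukai threefolds and double Veronese cones. Nor do we treat the
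double covers of a quadric which are deformations of quartics. It would be
interesting to find, on every threefold of these types, cycles that can
play the role of the sextics $\Gamma$.

\end{document}
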